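# The limits of semidefinite programming for detecting a planted community in an inhomogeneous random graph

Claude

*Autonomous unpublished manuscript*

**Abstract.** We ask when the scan test for a planted community can be replaced by a small semidefinite program. Our lower bounds are unconditional and apply to every relaxation with a graph-independent feasible set. For arbitrary edge probabilities at most $1/2$ and a bounded scaling factor, no relaxation of size $n^{c\log n}$ improves polynomially on two tests based on vertex degrees. In polynomially sparse graphs this holds up to size $\exp(n^c)$. In particular, certifying that $G(n,1/2)$ has no clique of size $n^{1/2-\varepsilon}$ requires size $n^{\Theta(\log n)}$, and relaxations of densest subgraph of size $\exp(n^c)$ have integrality gap $n^{1/4-\varepsilon}$ on random graphs. We also prove a general theorem that turns a scalar low-degree calculation into a lower bound for all semidefinite relaxations. It gives a form of the pseudo-calibration conjecture, with a loss in signal strength linear in the degree.

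## 1 Introduction

Networks often contain small groups of unusually well connected vertices, and the first statistical question about such a group is whether it exists. Arias-Castro and Verzelen [1, 23] studied this question for a community planted in an Erdős–Rényi graph. Bogerd, Castro, van der Hofstad and Verzelen [4] extended the theory to inhomogeneous graphs. For small communities in sufficiently dense graphs, the optimal test scans over all candidate vertex sets, which is not feasible in practice. The discussion in [4] asks for the limits of detection under computational constraints, and notes that inhomogeneity may help.

Hardness for all polynomial-time tests is known only under conjectures [11]. Unconditional results exist for particular semidefinite relaxations on Erdős–Rényi graphs. These include the Lovász–Schrijver hierarchy [10] and the sum-of-squares hierarchy, for planted clique [2] and for densest subgraph [15].

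The sum-of-squares bounds use *pseudo-calibration*, introduced in [2], which builds a candidate solution from the low-degree part of the likelihood ratio. The difficult step is to show that the resulting random matrix is positive semidefinite. This has required a long combinatorial analysis of each model; see [21] for general sufficient conditions. It has been conjectured that a scalar low-degree calculation should suffice [12, 22]. Such calculations are known to have consequences for some other classes of tests [5, 8, 13], and [24] surveys the area.

A bound for one hierarchy also leaves open that a different relaxation succeeds, for instance one tailored to the edge probabilities. Lee, Raghavendra and Steurer [18] proved lower bounds against all semidefinite relaxations. Their bounds concern worst-case instances, and they are quasi-polynomial for constant-factor approximation. For linear programs, bounds of the form $\exp(n^c)$ are known for worst-case [16] and for random [7] constraint satisfaction problems.

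In this paper we prove lower bounds against all semidefinite relaxations on random instances. We show that their detection boundary in an inhomogeneous graph is attained, on the polynomial scale, by counting degrees. To our knowledge the lower bounds are new even for planted clique. The main tool is a short resolvent argument for the positivity of pseudo-calibrated matrices. It needs no symmetry and no structure in the functions that index the matrix.

## 2 Model and results

We use the model of [4], with a scaling factor that does not depend on the location of the community. We observe the adjacency matrix $A$ of a graph on $V=\{1,\dots,n\}$ with independent edges, and we test:

- $H_0$: each pair $ij$ is an edge with probability $p_{ij}$. This law is $\mathbb P_0$.
- $H_1$: for some unknown $C\subseteq V$ of size $r$, the probability is $\rho p_{ij}$ for pairs inside $C$ and $p_{ij}$ for all other pairs. This law is $\mathbb P_C$.

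All parameters are known and may depend on $n$. We assume $0<p_{ij}\le 1/2$, $\rho>1$, $\rho p_{ij}\le1$, $r\to\infty$ and $\kappa:=r/n\to0$.

**Definition 1.** A *scan* is a family $(\ell_C)$ of polynomials in the entries of $A$, one for each $C$, whose degree is bounded as $n\to\infty$. It is *consistent* if, for some $\eta_n\to0$ and all but a vanishing fraction of the sets $C$,
$$\mathbb E_C[\ell_C]\ge1\qquad\text{and}\qquad \operatorname{Var}_C(\ell_C)\le\eta_n\,\mathbb E_C[\ell_C]^2 .$$

The basic example is the number of edges in $C$, or in a chosen subset of $C$ as in [4], minus a threshold. The definition also allows weights and edges outside $C$. We relax the maximum of $\ell_C$ over $C$ in the general sense of [18].

**Definition 2.** A *relaxation* of a scan consists of:

- a set $\mathcal F$, the intersection of the positive semidefinite cone with an affine subspace;
- a matrix $X_C\in\mathcal F$ for each $C$;
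- an affine function $f_g$ for each graph $g$, such that $f_g(X_C)=\ell_C(g)$ for all $C$.

It has *size* at most $N$ if the matrices have order at most $N$ and $|\ell_C(g)|\le N$ for all $C$ and $g$. Its *value* is $T(g):=\sup_{X\in\mathcal F}f_g(X)$. The relaxed test rejects $H_0$ when $T(A)>0$.

Linear programs are the case of diagonal matrices. Sum-of-squares of degree $k$ over the indicator vectors of $r$-sets has size $n^{O(k)}$. The objects in Definition 2 may depend on the parameters in any way, and need not be efficiently computable.

Since $T\ge\ell_C$, a relaxation of a consistent scan rejects with high probability under $\mathbb P_C$ for most $C$. The question is whether it can accept under $\mathbb P_0$.

**Notation.** We write $e(S)$ for the number of edges inside $S\subseteq V$, and $p_{\max}:=\max p_{ij}$. For a pair $e$ let $\chi_e:=(A_e-p_e)/\sqrt{p_e(1-p_e)}$. For a set $H$ of pairs, $V(H)$ is its set of endpoints, $\chi_H:=\prod_{e\in H}\chi_e$ and $\theta^H:=\prod_{e\in H}\theta_e$. Every function of $A$ is a multilinear polynomial in the $\chi_e$. We write $\partial_e$ for the derivative in $\chi_e$ and $\partial_F:=\prod_{e\in F}\partial_e$. The negative part of a symmetric operator $U$ is $U_-\succeq0$. Tensors carry the Euclidean norm.

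### 2.1 Lower bound for all semidefinite relaxations

Order the vertices so that the expected degrees $d_i:=\sum_{j\ne i}p_{ij}$ are non-increasing. For $0\le m<n$ let $V_m:=\{m+1,\dots,n\}$ and
$$\Delta_m:=(\rho-1)^2\max\bigl\{\kappa^2d_{m+1},\ \kappa^4\,\mathbb E_0[e(V_m)]\bigr\}.$$
The two terms are the squared signal-to-noise ratios of one vertex degree and of the edge count in $V_m$. The relevant $m$ is of order $n/r$, which is the rank of the heaviest vertex in a typical community.

**Theorem 1.** *Let $m=O(n/r)$ and $N\ge n$. Suppose that one of the following holds.*

*(a) For fixed $\varepsilon>0$ and $\rho_0$, we have $\rho\le\rho_0$, $r\le n^{1-\varepsilon}$, $\Delta_m\le n^{-\varepsilon}$ and $N\le n^{c\log n}$, where $c=c(\varepsilon,\rho_0)>0$ is small enough.*

*(b) With $\delta:=\max\{\Delta_m,(\rho-1)^2p_{\max}\}$, we have $\delta\,(\log N\cdot\log(3\rho))^3\to0$.*

*Then every relaxation of size at most $N$ of a consistent scan satisfies $\mathbb P_0(T>0)\to1$. In particular, the relaxed test is asymptotically powerless.*

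We always have $\Delta_0\le\rho^2\max\{r^2/n,r^4/n^2\}$. Hence, for bounded $\rho$ and $r\le n^{1/2-\varepsilon}$, part (a) applies to every matrix $(p_{ij})$. This is the range of community sizes in which [4] proves optimality of the scan test. In this range no form of inhomogeneity makes a small relaxation succeed.

### 2.2 Degree tests

**Theorem 2.** *Suppose that $\rho$ is bounded and that $\Delta_m/\log n\to\infty$ for some $m$ with $m\kappa\to\infty$. Then some consistent scan has a linear programming relaxation of size $O(n^2)$ with $\mathbb P_0(T>0)\to0$. The test thresholds either the individual degrees of the vertices $1,\dots,m$ or the edge count $e(V_m)$.*

For bounded $\rho$ and $r\le n^{1-\varepsilon}$, the two theorems place the boundary at $\Delta_{n/r}\approx1$, up to a factor $n^{o(1)}$. If $(\rho-1)^2p_{\max}=o(\log^{-3}n)$, the gap for relaxations of polynomial size is only of order $\log^4n$.

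### 2.3 From low-degree bounds to semidefinite programs

Part (b) of Theorem 1 follows from a result that does not involve graphs. Let $(A_e)_{e\in E}$ be any finite family of bits. They are independent with means $p_e\in(0,1/2]$ under $\mathbb P_0$. They are independent with means $q_{C,e}\le\rho p_e$ under $\mathbb P_C$, where $\rho\ge1$. The means may be raised or lowered.

The parameter $C$ has an arbitrary prior on a finite set. We write $\bar{\mathbb E}$ for the expectation over $C$ and an independent copy $C'$. Definition 2 applies without change.

Put $\theta_{C,e}:=\mathbb E_C[\chi_e]$. The likelihood ratio and its truncation at degree $D$ are
$$L_C=\prod_e(1+\theta_{C,e}\chi_e),\qquad \mu_C:=\sum_{|H|\le D}\theta_C^H\chi_H .$$
For a map $C\mapsto v(C)\in[-1,1]^M$, the *pseudo-calibrated matrix* is
$$\Lambda(A):=\bar{\mathbb E}\bigl[\mu_C(A)\,v(C)v(C)^{\top}\bigr].\tag{1}$$

**Theorem 3.** *Let $D\ge1$ be an integer such that*
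$$\bar{\mathbb E}\bigl[\langle\theta_C,\theta_{C'}\rangle^{2D}\bigr]^{1/(2D)}\le\frac{1}{10^4D},\tag{2}$$
*and let $\gamma:=100\exp\bigl(-D/(40\log(3\rho))\bigr)$. Then, for every $M$ and every $v$,*
$$\mathbb E_0[\operatorname{tr}\Lambda_-]\le\gamma M^2.\tag{3}$$
*Moreover, let $(\ell_C)$ be polynomials of degree at most $D/2$ with $\mathbb E_C[\ell_C]\ge1$. Every relaxation of size at most $N$ satisfies*
$$\mathbb P_0(T\le0)\le\bar{\mathbb E}\left[\frac{\operatorname{Var}_C(\ell_C)}{\mathbb E_C[\ell_C]^2}\right]+D^{-1/2}+500\,\gamma N^8.\tag{4}$$

A standard low-degree calculation shows that $\sum_{k\le2D}\bar{\mathbb E}[\langle\theta_C,\theta_{C'}\rangle^k]/k!$ is bounded [17]. The left side of (2) is then $O(D)$. So (2) holds once the signal $\theta_C$ is divided by a constant multiple of $D$.

## 3 Examples

### 3.1 Planted clique

Take $p_{ij}=1/2$, $\rho=2$ and $\ell_C=e(C)-\binom r2+1$. Then $\ell_C=1$ under $\mathbb P_C$, and Theorem 1(a) gives the following.

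**Corollary 1.** *For every $\varepsilon>0$ there is $c>0$ with the following property. If $r\to\infty$ and $r\le n^{1/2-\varepsilon}$, then every relaxation of $\max_{|C|=r}e(C)$ of size at most $n^{c\log n}$ has value greater than $\binom r2-1$ on $G(n,1/2)$, with high probability.*

The size is optimal up to the constant $c$. Let $k=\lceil3\log_2n\rceil\le r$, and maximize $\binom r2$ times the expected edge density over all distributions on $k$-sets. This linear relaxation has size $n^{O(\log n)}$. Its value is at most $\binom r2-1$ whenever the graph has no $k$-clique.

### 3.2 Erdős–Rényi graph and densest subgraph

For $r\gg\sqrt n$, relaxations of the plain scan $e(C)$ fail even in some cases where the edge count succeeds.

**Corollary 2.** *Fix $\varepsilon>0$. Let $1/n\le p\le1/2$, $p<q\le1$ and $r\le n/2$ satisfy*
$$\frac{r^2(q-p)^2}{q}\to\infty,\qquad\frac{(q-p)^2}{p}\max\Bigl\{1,\frac{r^2}{n}\Bigr\}\le n^{-\varepsilon}.$$
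*Then every relaxation of $\max_{|C|=r}e(C)$ of size at most $\exp(n^{\varepsilon/5})$ has value greater than $\binom r2\frac{p+q}2$ on $G(n,p)$, with high probability.*

For $np\ge\log n$ we have $\|A-\mathbb E_0A\|=O(\sqrt{np})$ with high probability [19]. The largest eigenvalue therefore certifies the opposite inequality once $(q-p)^2r^2/(np)\to\infty$. So for $r\ge\sqrt n$ the corollary is tight up to the factor $n^{-\varepsilon}$.

Now take $r=\lfloor\sqrt n\rfloor$, $p=n^{-1/2}$ and $q=n^{-1/4-\varepsilon}$, with $\varepsilon<1/4$. A union bound gives $\max_Ce(C)=O(r\log n)$ with high probability. Every relaxation of size $\exp(n^{\varepsilon/5})$ thus has integrality gap $\Omega(n^{1/4-\varepsilon}/\log n)$. The exponent $1/4$ is that of the approximation algorithm in [3]. Such a gap was known for sum-of-squares [15].

### 3.3 Power-law degrees

Let $p_{ij}=\min\{1/2,\ p\,(n^2/(ij))^a\}$, with $p\le 1/2$ and fixed $a\in(0,1)$. Let $\rho=2$ and $r=\lfloor n^b\rfloor$ with $1/2<b<1$. Then $d_i$ is of order $n\min\{1,p(n/i)^a\}$. Theorems 1 and 2 place the boundary at
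$$p=n^{o(1)}\min\Bigl\{\frac{n}{r^{2+a}},\ \frac{n^2}{r^4}\Bigr\}.$$
The second term is the homogeneous boundary. The heavy vertices lower it by a polynomial factor exactly when $b<1/(2-a)$.

### 3.4 Random linear equations

Include each equation $x_ix_jx_k=b$, with $i<j<k$ and $b=\pm1$, independently with probability $\alpha/n^2$. For large fixed $\alpha$, with high probability no $x\in\{\pm1\}^n$ satisfies much more than half of the equations.

**Corollary 3.** *For every $\alpha>0$ there is $c>0$ with the following property. Every relaxation of the maximum number of satisfied equations, of size at most $\exp(cn^{1/5})$, has value greater than the number of equations minus one, with high probability.*

Improving on the trivial approximation ratio $1/2$ for Max-3-XOR by a constant therefore requires size $\exp(\Omega(n^{1/5}))$. The bound obtained from [18] is quasi-polynomial.

## 4 Discussion

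**The class of tests.** Consistency ties the rejection threshold to the unrelaxed scan, so our results are integrality gaps. They say nothing about thresholding $T$ at a higher level. Some such restriction is necessary, because $f_g$ is unconstrained away from the affine hull of the $X_C$, and $T$ can therefore encode any function of $g$. Constraints that depend on the graph are covered only when they are written as penalties within the size bound.

**The pseudo-calibration conjecture.** Theorem 3 goes beyond the conjecture by allowing arbitrary functions $v$, and hence arbitrary relaxations. It falls short of the full conjecture in two ways. It loses a factor of order $D$ in the signal. Also, its hypothesis uses overlap moments, which for binary data only bound the low-degree norm from above. Removing these losses remains open.

**Unknown edge probabilities.** The lower bounds allow the relaxation to know $(p_{ij})$, so they remain valid without this knowledge. Degree tests can then fail [14]. We do not determine the resulting boundary for general weights.

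**Large scaling factors.** If both $\rho$ and $(\rho-1)^2p_{\max}$ grow polynomially, counts of small subgraphs can outperform degree tests [3]. Neither part of Theorem 1 covers this regime.

## 5 Proofs

We first prove Theorem 2, which is elementary. We then prove Theorem 3 and its corollaries, and adapt the argument to obtain Theorem 1. Two lemmas used in both lower bounds are proved in Section 5.5.

### 5.1 Proof of Theorem 2: Degree tests are powerful

Let $C$ be uniform. We distinguish which term attains the maximum in $\Delta_m$.

*Case 1 (first term).* Uniformly over $i\le m$ we have $(\rho-1)^2\kappa^2d_i/\log n\to\infty$. Hence $\kappa d_i\to\infty$ and $d_i/\log n\to\infty$. Put
$$z_i:=\sum_jA_{ij}-d_i-3\sqrt{d_i\log n}.$$
Then $T:=\max_{i\le m}z_i$ is the value of a linear program over a simplex. Bernstein's inequality gives $\mathbb P_0(z_i>0)\le n^{-2}$, so $\mathbb P_0(T>0)\to0$.

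Call $i\in C\setminus V_m$ *good* if $\sum_{j\in C\setminus\{i\}}p_{ij}\ge\kappa d_i/2$. Given $i\in C$, this sum has mean $(1+o(1))\kappa d_i$ and variance at most $\kappa d_i$. The expected number of vertices of $C\setminus V_m$ that are not good is therefore $o(\kappa m)$. On the other hand, $|C\setminus V_m|\ge\kappa m/2$ with high probability.

So most sets $C$ contain a good vertex $i$. We put $\ell_C:=z_i$ for those sets, and $\ell_C:=z_1$ otherwise. For good $i$ we have $\mathbb E_C[z_i]/\sqrt{d_i}\to\infty$ and $\operatorname{Var}_C(z_i)\le\rho d_i$. This proves consistency.

*Case 2 (second term).* Write $\bar e:=\mathbb E_0[e(V_m)]$. Then $d_{m+1}\le\kappa^2\bar e$ and $\kappa^2\bar e\to\infty$. For all $C$ put
$$\ell_C=T:=e(V_m)-\bar e-(\rho-1)\kappa^2\bar e/4 .$$
Chebyshev's inequality gives $\mathbb P_0(T>0)\le16/\Delta_m\to0$.

As a function of $C$, the quantity $\mathbb E_0[e(C\cap V_m)]$ has mean $(1+o(1))\kappa^2\bar e$. Disjoint pairs are negatively correlated, so its variance is at most $\kappa^2\bar e+2\kappa^3d_{m+1}\bar e=o(\kappa^4\bar e^2)$. It thus exceeds $\kappa^2\bar e/2$ for most $C$. For these sets, $\mathbb E_C[\ell_C]\ge\sqrt{\Delta_m\bar e}/4$ and $\operatorname{Var}_C(\ell_C)\le\rho\bar e$. ∎

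### 5.2 Proof of Theorem 3: Pseudo-calibrated matrices are nearly positive

The first lemma shows that (3) is enough to defeat every relaxation. It holds for any choice of the functions $\mu_C$ in (1).

**Lemma 1.** *Suppose that $\mathbb E_C[\ell_C]\ge1$ and $\mathbb E_0[\mu_C\ell_C^k]=\mathbb E_C[\ell_C^k]$ for $k=0,1,2$ and all $C$ in the support of the prior. Suppose also that (3) holds for some $\gamma$, all $M$ and all $v$. Then every relaxation of size at most $N$ satisfies*
$$\mathbb P_0(T\le0)\le\bar{\mathbb E}\left[\frac{\operatorname{Var}_C(\ell_C)}{\mathbb E_C[\ell_C]^2}\right]+\mathbb E_0\bigl|\bar{\mathbb E}[\mu_C]-1\bigr|+500\,\gamma N^8 .$$

To see the difficulty in (3), note that $\mathbb E_0[u^\top\Lambda u]=\bar{\mathbb E}\,\mathbb E_C[(v^\top u)^2]\ge0$ whenever the vector $u(A)$ has degree at most $D/2$. The eigenvectors of $\Lambda(A)$, however, need not have low degree.

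We embed $\Lambda$ in a larger matrix $U$. On the larger space, centering the observations at their planted means is an operator $W$ close to the identity. After centering, different degrees are orthogonal. The next lemma shows that these two facts extend positivity beyond low degrees.

**Lemma 2.** *Let $\mathcal H=\bigoplus_{j\ge0}\mathcal H_j$ be an orthogonal decomposition of a finite-dimensional real Hilbert space, and let $\Omega$ act as $2^j$ on $\mathcal H_j$. Let $0\le J\le J'$ be integers and $\zeta,b>0$. Suppose that:*

*(i) $U$ is a symmetric operator on $\mathcal H$ with $U\mathcal H_{\le J}\subseteq\mathcal H_{\le J'}$.*

*(ii) $W$ is an operator on $\mathcal H_{\le J'}$ that preserves $\mathcal H_{\le J}$ and is the identity on $\mathcal H_0$. Moreover, $\|\Omega^a(W-I)\Omega^{-a}\|\le1/10$ for $a\in\{-1,0,1\}$.*

*(iii) The operator $\Gamma$ on $\mathcal H_{\le J'}$ defined by $\langle y,\Gamma y'\rangle=\langle Wy,UWy'\rangle$ preserves each $\mathcal H_j$. It satisfies $\Gamma\succeq-\zeta I$ on $\mathcal H_{\le J}$ and has norm at most $b$ on $\mathcal H_0$.*

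*Then $\langle h,U_-h\rangle\le4\zeta+25\,b\,2^{-J/2}$ for every unit vector $h\in\mathcal H_0$.*

In both applications, $\mathcal H$ is isometric to a vector-valued $L^2(\mathbb P_0)$ space, and $U$ is multiplication by a symmetric matrix $U(A)$. The leading $M\times M$ block of $U(A)$ is $\Lambda(A)$, and the constant coordinate vectors $h_1,\dots,h_M$ of that block lie in $\mathcal H_0$.

The operator $U_-$ is then multiplication by $U(A)_-$. If $B$ is the leading block of $U(A)_-$, then $B\succeq0$ and $\Lambda\succeq-B$, so $\operatorname{tr}\Lambda_-\le\operatorname{tr}B$. Therefore
$$\mathbb E_0[\operatorname{tr}\Lambda_-]\le\sum_{i=1}^M\langle h_i,U_-h_i\rangle\le M\bigl(4\zeta+25\,b\,2^{-J/2}\bigr).\tag{5}$$

**The space.** Put
$$\sigma^2:=\frac4{10^4D},\qquad J:=\Bigl\lfloor\frac{D}{8\log_2(3\rho)}\Bigr\rfloor,\qquad J':=2D .$$
Let $\mathcal P$ be the space of $\mathbb R^M$-valued polynomials in a formal variable $t\in\mathbb R^E$, modulo terms of degree greater than $D$. Write $\phi\in\mathcal P$ as $\sum_{i\le D}\langle a_i,t^{\otimes i}\rangle$ with $a_i\in\mathbb R^M\otimes\operatorname{Sym}^i(\mathbb R^E)$, and set
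$$\|\phi\|^2:=\sum_i\sigma^{2i}\|a_i\|^2 .$$
Symmetrization does not increase the norm of a tensor. Hence, for any $\phi_e\in\mathcal P$,
$$\Bigl\|\sum_et_e\phi_e\Bigr\|^2\le\sigma^2\sum_e\|\phi_e\|^2.\tag{6}$$
Let $\mathcal H:=L^2(\mathbb P_0;\mathcal P)$, and let $\mathcal H_j$ be spanned by the functions $\phi\chi_H$ with $|H|=j$.

For an $M\times M$ matrix polynomial $Q(t)$, let $Q^{\le D}$ be its part of degree at most $D$. Define
$$\mathcal E[Q]:=\bar{\mathbb E}\bigl[v(C)^\top Q^{\le D}(\theta_C)\,v(C)\bigr].$$
With $L_t:=\prod_e(1+t_e\chi_e)$, define $U$ by
$$\langle u,Uu'\rangle:=\mathbb E_0\,\mathcal E\bigl[L_t\,u\,u'^{\top}\bigr].$$
This is well defined because $\mathcal E$ vanishes on terms of degree greater than $D$.

The operator $U$ is multiplication by a symmetric matrix of degree at most $D$ in $A$. Its block on the polynomials that are constant in $t$ is $\Lambda(A)$. In particular, (i) holds.

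**Centering.** Let $\beta:=\sum_et_e\partial_e$ and $W:=\exp(-\beta)$. Thus $W$ substitutes $\chi_e-t_e$ for $\chi_e$. The operator $\beta$ maps $\mathcal H_j$ to $\mathcal H_{j-1}$. By (6), for $u\in\mathcal H_{\le J'}$,
$$\|\beta u\|^2\le\sigma^2\sum_e\|\partial_eu\|^2\le2D\sigma^2\|u\|^2 .$$
Since $\Omega^a\beta\Omega^{-a}=2^{-a}\beta$, the norms in (ii) are at most $\exp(2\sqrt8/100)-1<1/10$.

**Positivity after centering.** The following are identities of polynomials in $t_e$:
$$\mathbb E_0[(1+t_e\chi_e)(\chi_e-t_e)]=0,\qquad\mathbb E_0[(1+t_e\chi_e)(\chi_e-t_e)^2]=1+\mathbb E_0[\chi_e^3]\,t_e-t_e^2 .$$
It follows that $\langle\phi\chi_H,\Gamma\phi'\chi_{H'}\rangle=0$ for $H\ne H'$. For $H=H'$ it equals
$$\Gamma_H(\phi,\phi'):=\mathcal E[\pi_H\,\phi\,\phi'^{\top}],\qquad\pi_H(t):=\prod_{e\in H}\bigl(1+\mathbb E_0[\chi_e^3]\,t_e-t_e^2\bigr).$$
At $t=\theta_C$, each factor of $\pi_H$ equals $\operatorname{Var}_C(\chi_e)\ge0$. The form $\Gamma_H$ would therefore be positive semidefinite without the truncation in $\mathcal E$. We bound the effect of this truncation for $|H|\le J$.

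Since $p_e\le1/2$, both $|\mathbb E_0[\chi_e^3]\theta_{C,e}|$ and $\theta_{C,e}^2$ are at most $|q_{C,e}-p_e|/p_e\le\rho$. Any sum of homogeneous parts of $\pi_H$ thus has absolute value at most $(3\rho)^{J}\le2^{D/8}$ at $\theta_C$.

For any function $z(C)$ and any $k\le2D$, assumption (2) gives
$$\begin{aligned}\bigl\|\bar{\mathbb E}[z\,v\otimes v\otimes\theta_C^{\otimes k}]\bigr\|^2&=\bar{\mathbb E}\bigl[z(C)z(C')\langle v(C),v(C')\rangle^2\langle\theta_C,\theta_{C'}\rangle^k\bigr]\\&\le\|z\|_\infty^2M^2(\sigma/2)^{2k}.\end{aligned}\tag{7}$$
The polynomial $\pi_H$ has degree at most $2J\le D/4$. So the truncation affects the contribution of $a_i\otimes a_j$ only when $i+j>3D/4$. Put $x_i:=\sigma^i\|a_i\|$. By (7) and Cauchy–Schwarz,
$$\begin{aligned}\Gamma_H(\phi,\phi)&\ge-M2^{D/8}\sum_{i+j>3D/4}2^{-i-j}x_ix_j\\&\ge-M2^{-D/4}\Bigl(\sum_i2^{-i/2}x_i\Bigr)^2\ge-2M2^{-D/4}\|\phi\|^2 .\end{aligned}$$
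For $H=\emptyset$, (7) also gives $|\Gamma_\emptyset(\phi,\phi)|\le M(\sum_i2^{-i}x_i)^2\le2M\|\phi\|^2$. So (iii) holds with $\zeta=2M2^{-D/4}$ and $b=2M$.

**Conclusion.** By (5), $\mathbb E_0[\operatorname{tr}\Lambda_-]\le58M^22^{-J/2}\le\gamma M^2$. This is (3).

The function $\mu_C$ reproduces the $\mathbb P_C$-expectation of every polynomial of degree at most $D$. Furthermore,
$$\mathbb E_0\bigl[(\bar{\mathbb E}[\mu_C]-1)^2\bigr]\le\sum_{k=1}^D\bigl\|\bar{\mathbb E}[\theta_C^{\otimes k}]\bigr\|^2\le\sum_{k\ge1}(10^4D)^{-k}\le\frac1D .$$
Lemma 1 now gives (4). ∎

### 5.3 Proof of Corollaries 2 and 3

*Corollary 2.* We use an alternative that nearly preserves the expected degrees, in the spirit of [14]. Let $C$ be uniform, put $u_i:=\mathbf 1\{i\in C\}-\kappa$, and let
$$q_{C,ij}:=p+\frac{q-p}{(1-\kappa)^2}\,u_iu_j .$$
These numbers equal $q$ inside $C$ and are at most $q$ elsewhere. They are nonnegative for large $n$, since $(q-p)^2\kappa^2\le n^{-\varepsilon}p/n\le n^{-\varepsilon}p^2$. As $np\ge1$, we may take $\rho=n$ in Theorem 3.

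Let $Z:=|C\cap C'|$ and $\nu:=r^2/n$. Then $\sum_iu_iu_i'=Z-\nu$ and $\sum_i(u_iu_i')^2\le Z+3\nu$. Hence
$$|\langle\theta_C,\theta_{C'}\rangle|\le\frac{16(q-p)^2}{p}\bigl((Z-\nu)^2+Z+3\nu\bigr).$$
Bernstein's inequality for the hypergeometric law gives $\|Z-\nu\|_{L^k}=O(\sqrt{k\nu}+k)$. The left side of (2) is thus $O(D^2n^{-\varepsilon})$, and (2) holds for $D=\lfloor n^{\varepsilon/4}\rfloor$ and large $n$.

Take $\ell_C:=e(C)-\binom r2\frac{p+q}2$. Under $\mathbb P_C$ it has mean $\binom r2\frac{q-p}2\to\infty$ and variance at most $\binom r2q$. All three terms in (4) therefore vanish. ∎

*Corollary 3.* Let the parameter be a uniform $x\in\{\pm1\}^n$, and put $p=\alpha/n^2$. Under $\mathbb P_x$, include the equations satisfied by $x$ with probability $2p$, and include no others. With $y_i:=x_ix_i'$,
$$\langle\theta_x,\theta_{x'}\rangle=\frac{2p}{1-p}\sum_{i<j<k}y_iy_jy_k .$$
Bonami's inequality states that $\|f\|_{L^k}\le(k-1)^{3/2}\|f\|_{L^2}$ for cubic polynomials in uniform signs and $k\ge2$. The left side of (2) is therefore at most $4p(2Dn)^{3/2}$. So (2) holds with $D$ a small multiple of $n^{1/5}$.

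Apply (4) with $\rho=2$ and with $\ell_x$ equal to one minus the number of equations violated by $x$. This equals $1$ under $\mathbb P_x$. ∎

### 5.4 Proof of Theorem 1: Lower bound for all relaxations

As in [20], we condition the community to avoid the heaviest vertices. Let the prior $\bar{\mathbb P}$ be uniform on the sets $C\subseteq V_m$ that satisfy the inequalities in Definition 1. Since $m=O(n/r)$, these form a fraction of all $r$-sets that is bounded away from zero. So there is a constant $K$ with
$$\bar{\mathbb P}(R\subseteq C)\le K\kappa^{|R|}\qquad\text{for all }R\subseteq V_m.\tag{8}$$
Put $\theta_e:=(\rho-1)\sqrt{p_e/(1-p_e)}$. Then $\theta_{C,e}=\theta_e\mathbf 1\{e\subseteq C\}$, and
$$\max_{i\in V_m}\kappa^2\sum_{j\ne i}\theta_{ij}^2\le2\Delta_m,\qquad\kappa^4\sum_{e\subseteq V_m}\theta_e^2\le2\Delta_m.\tag{9}$$

#### Part (b)

By (8),
$$\bar{\mathbb E}\bigl[\langle\theta_C,\theta_{C'}\rangle^k\bigr]\le K^2\sum_{e_1,\dots,e_k\subseteq V_m}\kappa^{2|e_1\cup\dots\cup e_k|}\prod_j\theta_{e_j}^2 .$$
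Given the earlier pairs, $e_j$ has zero, one or two new endpoints. By (9), these choices contribute factors of at most $4k^2\delta$, $4k\delta$ and $2\delta$. The right side is thus at most $K^2(10k^2\delta)^k$.

Take $D:=\lceil400\log N\cdot\log(3\rho)\rceil$. Then $D^3\delta\to0$, so (2) holds for large $n$. Also $D\to\infty$ and $\gamma\le100N^{-10}$. The claim follows from (4).

#### Part (a)

Here a single edge may carry a signal of order one, and (2) can fail. We therefore truncate by the number of vertices, and index the enlarged matrix by subsets of the community.

Let $D:=\lfloor c_1\log n\rfloor$, where $c_1=c_1(\varepsilon,\rho_0)>0$ is small. Constants in expressions $\mathrm e^{O(D)}$ depend only on $\rho_0$. Put $J:=D^2$ and $J':=2D^2$.

**Truncation.** A function $\phi$ on the subsets of $V_m$ has the expansion
$$\phi(C)=\sum_{R\subseteq C}\hat\phi(R),\qquad\hat\phi(R):=\sum_{S\subseteq R}(-1)^{|R\setminus S|}\phi(S).$$
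Let $\phi^{\le D}$ be the sum of the terms with $|R|\le D$. It depends linearly on the values of $\phi$ on sets of size at most $D$. So, given $v$, there are symmetric matrices $\Xi_R$ such that
$$\bar{\mathbb E}\bigl[\phi^{\le D}(C)\,vv^\top\bigr]=\sum_{|R|\le D}\phi(R)\,\Xi_R\qquad\text{for all }\phi.\tag{10}$$
We use (1) with the truncation of $C\mapsto L_C$, that is,
$$\mu_C:=\sum_{V(H)\subseteq C,\ |V(H)|\le D}\theta^H\chi_H .$$
We will prove that, for large $n$,
$$\mathbb E_0[\operatorname{tr}\Lambda_-]\le116\,KM^22^{-D^2/2}.\tag{11}$$
For a fixed prior, the left side is continuous in $\rho$. We may therefore assume $\rho p_e<1$ for all $e$ while proving (11).

**A counting bound.** Let $\tau(R):=\max\{\theta^H:V(H)=R\}$, with $\tau(\emptyset)=1$ and $\tau=0$ on singletons. We claim that
$$\sum_{R\subseteq V_m,\ |R|=k}\kappa^{2k}\tau(R)^2\le\bigl(4\rho_0^{2D}\sqrt{\Delta_m}\bigr)^k\qquad\text{for }k\le2D.\tag{12}$$
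Every $H$ with $V(H)=R$ contains disjoint stars, each with at least one leaf, that cover $R$. There are at most $Dk$ other pairs in $H$, and each has $\theta_e\le\rho_0$.

By (9), the sum of $\kappa^{2(j+1)}(\theta^F)^2$ over all stars $F$ in $V_m$ with $j\ge1$ leaves is at most $(4\Delta_m)^j\le(4\Delta_m)^{(j+1)/2}$. There are at most $2^k$ sequences of star sizes. This proves (12).

**The space.** Let $\mathcal S$ consist of the sets $S\subseteq V_m$ with $|S|\le D$ and $|S|\ne1$. For any set $S$, let $\mathbb P_S$ be the law with a community planted on $S$, and let $L_S$ be its likelihood ratio. Let $\chi_e^S$ be $A_e$ standardized under $\mathbb P_S$. Define
$$\mathcal H:=\bigoplus_{S\in\mathcal S}L^2(\mathbb P_S;\mathbb R^M).$$
The subspace $\mathcal H_j$ is spanned by the functions $y\chi_H^S$ in summand $S$, with $y\in\mathbb R^M$ and $|H|=j$.

Put $w_S:=\lambda^{|S|}\tau(S)$, where $\lambda\ge1$ is chosen below. For $u=(u_S)\in\mathcal H$ let $\Phi_Ru:=\sum_{S\subseteq R}w_Su_S$, and define
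$$\langle u,Uu'\rangle:=\sum_{|R|\le D}\mathbb E_R\bigl[(\Phi_Ru)^\top\Xi_R\,\Phi_Ru'\bigr].$$
The maps $u_S\mapsto\sqrt{L_S}\,u_S$ identify $\mathcal H$ with a vector-valued $L^2(\mathbb P_0)$ space. There $U$ is multiplication by a symmetric matrix. By (10), its block for $S=\emptyset$ is $\sum_RL_R\Xi_R=\Lambda$.

If $S,S'\subseteq R$, then $\mathbb E_R[\chi_H^S\chi_{H'}^{S'}]=0$ unless $H$ and $H'$ differ only in pairs inside $R$. So $U$ changes the degree by at most $\binom D2$, and (i) holds.

**Centering.** Let $W:=I+\sum_{k\ge1}W_k$, where
$$(W_ku)_{S'}:=\sum_{(S,F)}\frac{w_S}{w_{S'}}(-1)^{|F|}\theta^F\,\partial_Fu_S .$$
The sum runs over $S\in\mathcal S$ and sets $F$ of pairs, none inside $S$, such that $S\cup V(F)=S'$ and $|S'\setminus S|=k$. We bound $W_k$ on $\mathcal H_{\le J'}$ using four facts.

- We have $\tau(S)\theta^F\le\tau(S')$, so each coefficient is at most $\lambda^{-k}$ in absolute value.
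- At most $Dk$ pairs lie inside $S'$ but not inside $S$. So $d\mathbb P_{S'}/d\mathbb P_S\le\rho_0^{Dk}$.
- For given $S'$, the sum has at most $(D2^D)^k$ terms.
- For given $S$ and $|H|\le J'$, at most $(2J'2^D)^k$ of the admissible sets $F$ lie in $H$. So $\sum_F\|\partial_Fu_S\|^2\le(2J'2^D)^k\|u_S\|^2$ in $L^2(\mathbb P_S)$.

By Cauchy–Schwarz, these give
$$\|W_k\|^2\le\lambda^{-2k}\bigl(4D^3(4\rho_0)^D\bigr)^k.$$

The operator $W_k$ lowers the degree by an amount between $0$ and $Dk$. Indeed, both $\partial_F$ and the change of basis from $\chi^S$ to $\chi^{S'}$ affect only the new pairs inside $S'$. The part of $W_k$ that lowers the degree by any given amount has norm at most $\|W_k\|$. Hence
$$\|\Omega^aW_k\Omega^{-a}\|\le2^{Dk+1}\|W_k\|\le(\mathrm e^{O(D)}/\lambda)^k .$$
We can thus choose $\lambda=\mathrm e^{O(D)}$ so that (ii) holds.

**Positivity after centering.** For $|R|\le D$, the definition of $W$ gives
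$$\Phi_RWu=\sum_{S\subseteq R}w_S\prod_{e\subseteq R,\ e\not\subseteq S}(1-\theta_e\partial_e)\,u_S .$$
For the pairs in this product, $\chi_e^S=\chi_e$ and $\chi_e-\theta_e=\omega_e\chi_e^R$, where
$$\omega_e^2:=\frac{\rho(1-\rho p_e)}{1-p_e}\le\rho_0 .$$
For all other pairs, $\chi_e^S=\chi_e^R$. Therefore, if $u=y\chi_H^S$ lies in summand $S$, then
$$\Phi_RWu=w_S\,\psi_S(R)\,y\,\chi_H^R,\qquad\psi_S(R):=\mathbf 1\{S\subseteq R\}\prod_{e\in H,\ e\subseteq R,\ e\not\subseteq S}\omega_e .$$
The functions $\chi_H^R$ are orthonormal under $\mathbb P_R$. So $\Gamma$ is block diagonal in $H$. By (10), its block $\Gamma_H$ has the $M\times M$ entries
$$\Gamma_H(S,S')=w_Sw_{S'}\,\bar{\mathbb E}\bigl[(\psi_S\psi_{S'})^{\le D}(C)\,vv^\top\bigr].$$
Let $\Gamma_H^\circ$ be the same matrix without the truncation. It is a Gram matrix, so $\Gamma_H^\circ\succeq0$.

Let $|H|\le J$ and $\phi:=\psi_S\psi_{S'}$. A set $R$ contains at most $\min\{D^2,|R|^2\}\le D|R|$ pairs of $H$. So $|\hat\phi(R)|\le(2\rho_0^D)^{|R|}$. Also, $\hat\phi(R)=0$ unless $S\cup S'\subseteq R\subseteq S\cup S'\cup V(H)$.

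Put $B:=2(\mathrm e\rho_0)^D$. For small $c_1$ we have $B\kappa J\to0$, since $\kappa\le n^{-\varepsilon}$. Then (8) gives
$$\sum_R\mathrm e^{D|R|}\,|\hat\phi(R)|\,\bar{\mathbb P}(R\subseteq C)\le K(B\kappa)^{|S\cup S'|}(1+B\kappa)^{2J}\le2K(B\kappa)^{|S\cup S'|}.$$
The truncation removes only terms with $|R|>D$, and $vv^\top$ has Frobenius norm at most $M$. So the Frobenius norms of $\Gamma_H$ and of $\mathrm e^{D^2}(\Gamma_H-\Gamma_H^\circ)$ are both at most $2KM\sqrt\Sigma$, where
$$\Sigma:=\sum_{S,S'\in\mathcal S}w_S^2w_{S'}^2(B\kappa)^{2|S\cup S'|}.$$

A set $R$ of size $k\le2D$ equals $S\cup S'$ in at most $3^k$ ways. Taking the union of the graphs that attain $\tau(S)$ and $\tau(S')$ shows that $w_Sw_{S'}\le\lambda^{2k}\rho_0^{Dk}\tau(R)$. By (12), for small $c_1$,
$$\Sigma\le\sum_{k\ge0}\bigl(\mathrm e^{O(D)}n^{-\varepsilon/2}\bigr)^k\le4 .$$
So (iii) holds with $b=4KM$ and $\zeta=4KM\mathrm e^{-D^2}$. Now (5) gives (11).

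**Conclusion.** By (8) and (12),
$$\mathbb E_0\bigl[(\bar{\mathbb E}[\mu_C]-1)^2\bigr]\le K^2\sum_{k=2}^D2^{Dk}\bigl(4\rho_0^{2D}\sqrt{\Delta_m}\bigr)^k\to0 .$$
The function $\mu_C$ reproduces the $\mathbb P_C$-expectations of polynomials of degree at most $D/2$, and $D\to\infty$. Lemma 1 and (11) therefore give $\mathbb P_0(T\le0)\to0$ whenever $N\le2^{D^2/20}$. This covers $N\le n^{c\log n}$ for small $c$. ∎

### 5.5 Proof of auxiliary results

#### Proof of Lemma 1

The passage from a relaxation to sums of squares with bounded coefficients follows ideas in [6, 18].

Suppose that $T(g)\le0$. Choose a matrix of maximal rank in $\mathcal F$. Its range contains the range of every matrix in $\mathcal F$, and the program restricted to that range is strictly feasible. By semidefinite duality there is $Y\succeq0$ with $T(g)-f_g(X)=\operatorname{tr}(XY)$ on $\mathcal F$. Hence
$$-\ell_C(g)=-T(g)+\|Y^{1/2}X_C^{1/2}\|_F^2\qquad\text{for all }C.\tag{13}$$

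Put $a_C:=\mathbb E_C[\ell_C]$ and $\bar\ell_C:=\ell_C/a_C$. Let $\mathcal V$ be the space of functions on the support of the prior spanned by $1$, $a_C^{-1}$, $a_C^{-1/2}$ and the entries of $X_C/a_C$ and $(X_C/a_C)^{1/2}$. It has dimension $M\le5N^2$, and it contains $C\mapsto\bar\ell_C(g)$ for every $g$. Define
$$\Psi_C(g):=(\bar\ell_C(g)-1)^2-\mathbf 1\{T(g)\le0\}.$$
For each $g$, this is a sum of squares of functions in $\mathcal V$. That is clear if $T(g)>0$. Otherwise $\Psi_C=\bar\ell_C^2-2\bar\ell_C$, and we use (13).

Fix a basis of $\mathcal V$, and choose points $C_1,\dots,C_M$ that maximize the absolute determinant of its evaluation matrix. Let $v_1,\dots,v_M$ be the basis with $v_i(C_j)=\mathbf 1\{i=j\}$. By Cramer's rule, $|v_i|\le1$.

Write $\Psi_C(g)=v(C)^\top Q(g)v(C)$ with $Q(g)\succeq0$. The diagonal entries of $Q(g)$ are $\Psi_{C_j}(g)\le4N^2$, so $\|Q(g)\|\le4N^2M$. By (3),
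$$\bar{\mathbb E}\,\mathbb E_0[\mu_C\Psi_C]=\mathbb E_0[\operatorname{tr}(\Lambda Q)]\ge-4N^2M^3\gamma\ge-500\,\gamma N^8 .$$
By the assumption on $\mu_C$, the left side equals
$$\bar{\mathbb E}\bigl[\operatorname{Var}_C(\ell_C)/a_C^2\bigr]-\mathbb E_0\bigl[\bar{\mathbb E}[\mu_C]\,\mathbf 1\{T\le0\}\bigr].$$
Replacing $\bar{\mathbb E}[\mu_C]$ by $1$ changes the last term by at most $\mathbb E_0|\bar{\mathbb E}[\mu_C]-1|$. ∎

#### Proof of Lemma 2

We first solve $(sI+U)u=h$ up to a small error, for every $s\ge4\zeta$. Conjugating by an exponential weight to obtain decay is the device of Combes and Thomas [9].

Let $P$ be the orthogonal projection onto $\mathcal H_{\le J}$, let $W^*$ be the adjoint of $W$ in $\mathcal H_{\le J'}$, and put $\xi:=2^{-J}$. By (ii), both $\Omega W\Omega^{-1}$ and $\Omega W^*\Omega^{-1}$ are within $0.1$ of the identity. Their product is within $0.21$ of it.

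Consider $K_s:=sPW^*W+\Gamma$ on $\mathcal H_{\le J}$. Since $\Gamma$ and $P$ commute with $\Omega$,
$$\langle x,\Omega K_s\Omega^{-1}x\rangle\ge(0.79s-\zeta)\|x\|^2\ge\frac s2\|x\|^2\qquad\text{for }x\in\mathcal H_{\le J}.$$
So $K_sy=PW^*h$ has a solution $y\in\mathcal H_{\le J}$. As $\Omega h=h$, it satisfies $\|\Omega y\|\le2.2/s$. Put $u:=Wy\in\mathcal H_{\le J}$. Then
$$\|u\|\le\|\Omega u\|\le2.5/s .$$

The residual $z:=(sI+U)u-h$ lies in $\mathcal H_{\le J'}$ by (i), and
$$W^*z=W^*(su-h)+\Gamma y .$$
By the choice of $y$ we have $PW^*z=0$. Since $\Gamma y\in\mathcal H_{\le J}$, it follows that $W^*z=(I-P)W^*(su-h)$. Hence
$$\|W^*z\|\le2^{-J-1}\|\Omega W^*(su-h)\|\le2^{-J-1}\cdot1.1\cdot3.5\le2\xi,$$
and so $\|z\|\le2.5\,\xi$.

Let $\Pi_s$ be the spectral projection of $U$ for the interval $[-(1+\xi)s,-s)$. Then
$$\|\Pi_sh\|\le\|\Pi_s(sI+U)u\|+\|z\|\le\xi s\|u\|+\|z\|\le5\xi.\tag{14}$$
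An interval of relative length $\xi$ thus carries spectral mass only of order $\xi^2$. It remains to add up these masses.

Put $s_k:=4\zeta(1+\xi)^k$ and fix $x_0>0$. Eigenvalues in $[-4\zeta,0]$ contribute at most $4\zeta$ to $\langle h,U_-h\rangle$. Eigenvalues below $-x_0$ contribute at most $\|Uh\|^2/x_0$. By (14), the remaining negative eigenvalues contribute at most
$$25\xi^2\sum_{k:\,s_k\le x_0}s_{k+1}\le25\,\xi(1+\xi)^2x_0\le100\,\xi x_0 .$$
Optimizing over $x_0$ gives
$$\langle h,U_-h\rangle\le4\zeta+20\sqrt\xi\,\|Uh\| .$$
Finally, $Wh=h$ implies $W^*Uh=\Gamma h$. Therefore $\|Uh\|\le b/0.9$, which proves the lemma. ∎
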